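\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ls}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\bff}{\mathbf f}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dv}{\operatorname{div}}
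\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Optimal Gevrey stability of subsonic boundary layers]{Optimal Gevrey stability of subsonic boundary layers for the compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the isentropic compressible Navier--Stokes equations with small viscosity and the no-slip condition in a half-space of dimension two or three. We prove that concave shear layers of Prandtl type are nonlinearly stable at every Mach number below one, on a time interval independent of the viscosity. The perturbations are polynomially small in the viscosity, of Gevrey class $\frac32$ in the tangential variables and $H^1$ in the normal variable. The layer may depend on time and its concavity may degenerate. Previous justifications of the Prandtl expansion for this system require analyticity, and the known Tollmien--Schlichting waves show that the index $\frac32$ in our linear estimate cannot be improved.
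\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem and related results}
We consider a viscous isentropic gas above a flat wall, in dimension $d=2$ or $3$:
\begin{equation}\label{CNS}
\left\{\begin{aligned}
&\pa_t\varrho+\dv(\varrho\bV)=0,\\
&\varrho(\pa_t+\bV\cdot\na)\bV+\na P(\varrho)-\e^2\cL\bV=\varrho F(t,y/\e)e_1,\\
&\bV|_{y=0}=0,\qquad(\varrho,\bV)|_{t=0}=(\varrho_0,\bV_0).
\end{aligned}\right.
\end{equation}
Here $(x,y)\in\Omega=\mathbb T^{d-1}\times\R_+$, $0<\e\le1$, and $\cL=\Delta+\mu\na\dv$ with $\mu\ge0$. The pressure $P$ is real analytic on $(0,\infty)$. We choose units in which $P'(1)=1$, so that the sound speed is one.

As $\e\to0$, the no-slip condition is lost in a layer of width $\e$. The basic examples are shear layers. A profile $U(t,Y)$ with $U(t,0)=0$ gives the exact solution
\[
\varrho=1,\qquad\bV=\bU:=U(t,y/\e)e_1,\qquad F=\pa_tU-\pa_Y^2U,
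\]
and there is no force when $U$ solves the heat equation. With $D=\pa_t+\bU\cdot\na$, the linearization of \eqref{CNS} at this solution is
\begin{equation}\label{LCNS}
\left\{\begin{aligned}
&D\rho+\dv\bu=0,\\
&D\bu+u_d\,\pa_y\bU+\na\rho+\e^2\rho\,\pa_y^2\bU-\e^2\cL\bu=0,\qquad\bu|_{y=0}=0 .
\end{aligned}\right.
\end{equation}
Since $\pa_y\bU$ has size $\e^{-1}$, the standard energy estimate controls \eqref{LCNS} only for times of order $\e$. The question is which perturbations stay small for times of order one.

We first recall the incompressible theory. The Prandtl expansion holds for analytic data \cite{SC} and for vorticity supported away from the wall \cite{Mae}, and it can fail for Sobolev data \cite{Gr}. Grenier, Guo and Nguyen \cite{GGN} constructed Tollmien--Schlichting waves, which grow like $e^{c|k|^{2/3}t}$ at suitable tangential frequencies $k$, even for concave profiles. Gevrey class $\frac32$ is therefore the natural limit. In two dimensions, G\'erard-Varet, Maekawa and Masmoudi reached it for steady, strictly concave shear layers in \cite{GMM}, see also Chen, Wu and Zhang \cite{CWZ}, and for general concave layers in \cite{GMM1}. The method of \cite{GMM1} splits the solution into a part with an artificial slip condition, for which concavity gives an energy estimate, and a boundary corrector. Wang and Wang \cite{WW} used this splitting to justify the hydrostatic approximation in a thin domain in Gevrey class $\frac32$. It was applied to the linearized triple-deck and hydrostatic equations in \cite{GIM}.

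Much less is known for compressible flow. With a Navier slip condition the layer is weak, and Sobolev data can be treated \cite{Pa}. For the no-slip condition, Sueur \cite{Su} proved a criterion of Kato type, and steady layers are studied in \cite{LYZ,GW}. For the unsteady problem, Wang, Wang and Zhang \cite{WWZ} justified the Prandtl expansion in two dimensions, for data that are analytic in both the tangential and the normal variable. In the other direction, Yang and Zhang \cite{YZ} constructed Tollmien--Schlichting waves for \eqref{LCNS} at Mach numbers below $1/\sqrt3$. Masmoudi, Wang, Wu and Zhang \cite{MWWZ} did so at all Mach numbers below one. To our knowledge, the range between analyticity and these instabilities has remained open, even for the linear system \eqref{LCNS}.

We close this gap for concave subsonic shear layers. The key tool is the splitting of \cite{GMM1,WW}, which we apply to the potential vorticity in place of the stream function.

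\subsection{Statement of the main results}
Fix $M\in[0,1)$ and $A\ge1$. On $[0,1]\times\R_+$ we assume that the layer is subsonic and concave up to $O(\e^2)$,
\begin{equation}\label{H1}
U(t,0)=0,\qquad0\le U\le M,\qquad\pa_Y^2U\le A\e^2,
\end{equation}
and that
\begin{equation}\label{H2}
(1+Y)\big(|\pa_tU|+|\pa_YU|\big)+(1+Y)^2\Big(\sum_{l=2}^4|\pa_Y^lU|+\sum_{l=1}^2|\pa_t\pa_Y^lU|\Big)\le A .
\end{equation}
The profile may depend on $\e$. The term $A\e^2$ leaves room for an outer shear flow $U^E(t,\e Y)$ that is not concave.

For $f=\sum_{k\in\mathbb Z^{d-1}}f_k(y)e^{ik\cdot x}$, $\kk=(1+|k|^2)^{1/2}$ and $\tau_0>0$, we set
\[
\|f_k\|_{H^j_k}=\sum_{l\le j}\kk^{j-l}\|\pa_y^lf_k\|_{L^2(\R_+)},\qquad
\|f\|_{G^j}=\sum_ke^{\tau_0\kk^{2/3}}\|f_k\|_{H^j_k}.
\]

\begin{theorem}\label{thm:lin}
Assume \eqref{H1} and \eqref{H2}. There are $\lambda,C\ge1$, depending only on $A,M,\mu$, with the following property. For all $\e\in(0,1]$, $k\in\mathbb Z^{d-1}$ and $t\in[0,1]$, the solution of \eqref{LCNS} with data $e^{ik\cdot x}(\rho_k,\bu_k)(0)$, where $(\rho_k,\bu_k)(0)\in H^1\times H^1_0$, satisfies
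\[
\|(\rho_k,\bu_k)(t)\|_{H^1_k}\le C\e^{-8}e^{\lambda\kk^{2/3}t}\,\|(\rho_k,\bu_k)(0)\|_{H^1_k}.
\]
\end{theorem}

For the nonlinear problem we also require
\begin{equation}\label{H3}
|\pa_Y^jF|\le A^{j+1}j!\qquad\text{for all }j\ge0,
\end{equation}
which is trivially true in the unforced case. We call a solution of \eqref{CNS} on $[0,T]$ \emph{strong} if $\varrho$ is bounded above and away from zero, and
\[
\varrho-1\in L^\infty_tH^1,\qquad\bV-\bU\in H^1_tL^2\cap L^2_tH^2,\qquad\na\bV\in L^2_tL^\infty .
\]

\begin{theorem}\label{thm:main}
Assume \eqref{H1}--\eqref{H3}. Let $\tau_0>0$ and $T=\min\{1,\tau_0/\lambda\}$. There are $c_0,C>0$, depending only on $A,M,\mu,P$, such that the following holds for all $\e\in(0,1]$. If $\bV_0|_{y=0}=0$ and
\[
E_0:=\|(\varrho_0-1,\bV_0-\bU(0))\|_{G^1}\le c_0\e^{27},
\]
then \eqref{CNS} has a unique strong solution on $[0,T]$, and
\[
\sup_{t\in[0,T]}\big\|\big(\varrho-1,\ \bV-U(t,y/\e)e_1\big)\big\|_{L^2\cap L^\infty(\Omega)}\le C\e^{-14}E_0 .
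\]
\end{theorem}

\begin{remark}
Both theorems apply to the unforced layer $U=M\operatorname{erf}\big(Y/(2\sqrt{1+t})\big)$, whose concavity degenerates at the wall. They also apply to the steady profiles $M(1-e^{-Y})$ and $M\tanh Y$.
\end{remark}

\begin{remark}
The exponent $\frac23$ is sharp at every Mach number $M\in(0,1)$. Let $U=M(1-e^{-Y})$. After a change of units, \cite[Theorem 1.1]{MWWZ} gives, for all small $\e$, solutions of \eqref{LCNS} with $|k|\sim\e^{-3/4}$ and growth rate comparable to $\e^{-1/2}\sim|k|^{2/3}$. Hence Theorem \ref{thm:lin} is false with any smaller exponent, whatever power of $\e$ is allowed in front. Some restriction on $M$ is also to be expected, since supersonic layers can carry inviscid acoustic instabilities \cite{MWWZ1}.
\end{remark}

\begin{remark}
We have not optimized the powers of $\e$. Layers that depend on $x$, and heat-conducting gases, are not treated here.
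\end{remark}

\subsection{Sketch of the proof}
\begin{enumerate}
\item {\bf Pass to Lagrangian coordinates.} Transport of the density in the normal direction does not preserve tangential Gevrey regularity. We remove this transport by using the displacement of the particles relative to the shear flow; compare \cite{Da}. In terms of Alinhac's good unknown \cite{Al}, the linear part is exactly \eqref{LCNS} and the nonlinear terms lose no derivatives. An estimate for \eqref{LCNS} with polynomial losses in $\e$ is then enough.

\item {\bf Separate sound from vorticity.} We rescale $(t,x,y)$ by $\e$, fix a wave number $\al=\e|k|$ and use the weight $e^{-\si t}$. Squire's transformation \cite{Sq} reduces the problem to $d=2$. Every error term will carry a positive power of
\[
\ka=\de\Big(1+\frac\al\si\Big),\qquad\de=\sqrt{\e/\si}.
\]
This quantity is small when $\si\gg\e\kk^{2/3}$, which is the Gevrey $\frac32$ condition. Since $M<1$, a cut-off in the time frequency splits the solution into two parts. One has no critical layer. The other moves subsonically relative to the flow at every height.

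\item {\bf Estimate the acoustic part.} For the first part we use Galbrun's equation for the displacement \cite{Ga} and its canonical energy \cite{FS}, in a frame moving at speed $M/2$. The viscous term has a good sign, and no corrector is needed.

\item {\bf Use an artificial boundary condition for the vortical part.} Let $q=\operatorname{curl}\bu-U'\rho$ be the potential vorticity and $W=\frac{1+M}2-U$. For steady $U$ and zero viscosity, the quantity
\[
\int|\bu|^2+|\rho|^2-2W\re(\rho\bar u_1)+\frac W{-U''}|q|^2
\]
is conserved. This is the compressible form of Arnold's functional, due to Holm, Marsden, Ratiu and Weinstein \cite{HMRW} and, for shallow water, to Ripa \cite{Ri}. It is positive because $0<W<1$, and it replaces the hydrostatic cancellation used in \cite{WW}. With viscosity, we write $q=q_{slip}+q_{bc}$, where $q_{slip}$ vanishes on the wall. We put only $q_{slip}$ in the last term and keep the true velocity in the others. As in \cite{GMM,GMM1}, the weight is regularized where $U''$ is small.

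\item {\bf Recover the no-slip condition.} Following \cite{WW}, the corrector $q_{bc}$ is an explicit Stokes layer plus a transport correction, generated by a slip velocity $h$. It leaves an error of size $\al\de\le\ka\si$, provided that $h$ is bounded by the energy. We bound $h$ by an elliptic estimate, which holds because the vortical part is subsonic. This bound takes the place of the inversion of the boundary operator in \cite{WW}.
\end{enumerate}

\subsection{Notations}\ 

\noindent - $a\ls b$ means $a\le Cb$, with $C$ depending only on $A,M,\mu$, and also on $P$ in the nonlinear estimates.

\noindent - In Sections \ref{sec:key}--\ref{sec:bc}, $\|\cdot\|$ and $\ip\cdot\cdot$ refer to $L^2(\R_t\times\R_+)$, and $|\cdot|_2$ is the norm of $L^2(\R_t)$. A prime on a coefficient denotes $\pa_y$.

\noindent - Hardy's inequality is used in the form $\|y^{-1}\int_0^y\phi\|\le2\|\phi\|$.

\section{Gevrey norms and preliminary lemmas}

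Let $\Phi(t,k)=(\tau_0-\lambda t)\kk^{2/3}$ on $[0,T]$, where $T=\min\{1,\tau_0/\lambda\}$. The constant $\lambda$ is fixed in Section \ref{sec:key}. For $p\in\{2,\infty\}$ we define
\[
\|f\|_{X^j_p}=\sum_k\big\|e^{\Phi(t,k)}f_k\big\|_{L^p(0,T;H^j_k)},\qquad
\|\bu\|_{\cX}=\|\bu\|_{X^2_2}+\|\pa_t\bu\|_{X^0_2}+\|\bu\|_{X^1_\infty}.
\]
Elements of $\cX$ are required to vanish at $y=0$. Note that $X^1_p\subset L^p_t(L^2\cap L^\infty)$.

\begin{lemma}\label{lem:prod}
For $j\in\{0,1\}$ and $p,p_1,p_2\in\{2,\infty\}$ with $\frac1p=\frac1{p_1}+\frac1{p_2}$,
\[
\|fg\|_{X^j_p}\ls\|f\|_{X^1_{p_1}}\|g\|_{X^j_{p_2}}.
\]
If $\mathsf c$ is analytic near $0$ and vanishes there to order $n\ge1$, then $Z\mapsto\mathsf c(Z)$ maps the ball of small radius $\Lambda$ in $X^1_\infty$ into $X^1_\infty$, with Lipschitz constant at most $C_{\mathsf c}\Lambda^{n-1}$.
\end{lemma}

\begin{proof}
Both $\Phi(t,\cdot)$ and $\langle\cdot\rangle$ are subadditive, and $H^1(\R_+)\subset L^\infty$. The first claim follows from H\"older's inequality in $t$ and $\ell^1*\ell^1\subset\ell^1$. For the second, expand $\mathsf c$ in a power series.
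\end{proof}

\begin{lemma}\label{lem:tr}
For $j\in\{0,1,2\}$,
\[
\|\phi\|_{X^j_\infty}\ls\e^{-j}\big(\|\phi(0)\|_{G^j}+\|D\phi\|_{X^j_2}\big),\qquad
\|\phi\,\pa_y\bU\|_{X^j_p}\ls\e^{-1-j}\|\phi\|_{X^j_p}.
\]
\end{lemma}

\begin{proof}
By \eqref{H2}, multiplication by $\exp\big(-ik_1\int_s^tU(s',y/\e)\,ds'\big)$ has norm $O(\e^{-j})$ on $H^j_k$. Apply Duhamel's formula and use that $\Phi$ decreases in $t$. The second bound follows from the Leibniz rule.
\end{proof}

\section{Error equations in Lagrangian coordinates}\label{sec:err}

Let $r$ solve $Dr=0$ with $r(0)=\varrho_0-1$. Given a field $\bw$ vanishing at $y=0$, define
\[
D\xi=\bw,\quad\xi(0)=0,\qquad\eta=\xi_d,\qquad\Psi=\mathrm{id}+\xi,\qquad J=\det\na\Psi .
\]
As long as $\Psi$ is a diffeomorphism of $\Omega$, we set
\begin{equation}\label{ansatz}
\bV\circ\Psi=\bU+\bw,\qquad\varrho\circ\Psi=\frac{1+r}J .
\end{equation}
Then $D\Psi=\bV\circ\Psi$. So the flow of $\bV$ is $\Psi$ composed with the volume-preserving flow of $\bU$, and the continuity equation holds automatically. Put $\na_\xi=(I+\na\xi)^{-T}\na$, and let $\cL_\xi$ be $\cL$ with $\na$ replaced by $\na_\xi$. The momentum equation becomes
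\begin{equation}\label{Lag}
D\bw+\pa_t\bU=\frac J{1+r}\Big[\e^2\cL_\xi(\bU+\bw)-\na_\xi P\Big(\frac{1+r}J\Big)\Big]+F\Big(t,\frac{y+\eta}\e\Big)e_1 .
\end{equation}

We introduce
\[
\bu=\bw-\eta\,\pa_y\bU,\qquad\rho=-\dv\xi .
\]
The field $\bu$ determines all the other unknowns. Indeed, we recover $\eta$ from $D\eta=u_d$, and then $\bw$ and $\xi$. Since $D\dv\xi=\dv\bw-\pa_y\bU\cdot\na\eta=\dv\bu$, we have
\begin{equation}\label{rho}
D\rho+\dv\bu=0,\qquad\rho(0)=0 .
\end{equation}

We now expand \eqref{Lag} at $(\bw,\xi,r)=0$, where it is satisfied. The identity $\cL_\xi(\bU\circ\Psi)=(\cL\bU)\circ\Psi$ shows that the linear part of $\cL_\xi(\bU+\bw)$ is $\cL\bu+\eta\,\pa_y^3\bU$. Using $\e^2\pa_y^2\bU+Fe_1=\pa_t\bU$, we find that the linear part of the right side of \eqref{Lag} is
\[
\e^2\cL\bu+\eta\,\pa_t\pa_y\bU-\e^2(\rho+r)\pa_y^2\bU-\na(\rho+r).
\]
On the left side, $D\bw=D\bu+u_d\pa_y\bU+\eta\,\pa_t\pa_y\bU$. With $\rho$ given by \eqref{rho}, define
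\[
\mathcal A\bu=D\bu+u_d\,\pa_y\bU+\na\rho+\e^2\rho\,\pa_y^2\bU-\e^2\cL\bu .
\]
Then \eqref{Lag} and the initial condition are equivalent to
\begin{equation}\label{err}
\mathcal A\bu=-\na r-\e^2r\,\pa_y^2\bU+\mathcal Q[\bu],\qquad\bu(0)=\bu_0:=\bV_0-\bU(0).
\end{equation}
To describe $\mathcal Q$, put $Z=(r,\na\xi)$ and let $\mathsf c_n$ denote analytic functions vanishing to order at least $n$ at the origin. Then $\mathcal Q[\bu]$ is a finite sum of terms
\begin{equation}\label{Q}
\e^2\mathsf c_1(Z)\na^2\bw,\quad\e^2\mathsf c_0(Z)\na Z\,\na\bw,\quad\mathsf c_2(Z)\pa_Y^2U,\quad\e\,\mathsf c_1(Z)\na Z\,\pa_YU,\quad\mathsf c_1(Z)\na Z,
\end{equation}
plus the series $\sum_{j\ge2}\frac1{j!}(\eta/\e)^j\,\pa_Y^jF\,e_1$. The derivatives of $U$ and $F$ are evaluated at $(t,y/\e)$.

\section{Proof of Theorems \ref{thm:lin} and \ref{thm:main}}

\subsection{The key linear estimate}
Both theorems rest on the following proposition. Its proof occupies Sections \ref{sec:key}--\ref{sec:bc}.

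\begin{proposition}\label{pro:key}
Assume \eqref{H1} and \eqref{H2}. There is $\lambda=\lambda(A,M,\mu)\ge1$ such that for every $\bff\in X^0_2$, the problem $\mathcal A\bu=\bff$, $\bu(0)=0$ has a unique solution in $\cX$, and
\[
\|\bu\|_{\cX}\ls\e^{-6}\|\bff\|_{X^0_2}.
\]
\end{proposition}

To include initial data, let $\bu^0=e^{t(\Delta-1)}\bu_0$ with the Dirichlet condition, so that $\|\bu^0\|_\cX\ls E_0$. Lemma \ref{lem:tr} gives
\[
\|\mathcal A\bu^0\|_{X^0_2}+\|r\|_{X^1_\infty}\ls\e^{-1}E_0 .
\]
Hence, if $\mathcal Q[\bu]$ in \eqref{err} is replaced by a given $\bff$, the solution satisfies
\begin{equation}\label{linear}
\|\bu\|_\cX\le C_1\big(\e^{-7}E_0+\e^{-6}\|\bff\|_{X^0_2}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lin}]
Take $\tau_0=\lambda$ and $\bff=0$, with data $(r,\bu)(0)=e^{ik\cdot x}(\rho_k,\bu_k)(0)$. Then $(\rho+r,\bu)$ solves \eqref{LCNS}, and $\|\rho\|_{X^1_\infty}\ls\e^{-1}\|\bu\|_\cX$ by Lemma \ref{lem:tr}. The claim follows from \eqref{linear}.
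\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We first estimate the nonlinear terms.

\begin{proposition}\label{pro:Q}
Let $\bu,\tilde\bu\in\cX$. Suppose that $\Lambda=\e^{-7}(\|\bu\|_\cX+\|\tilde\bu\|_\cX)+\e^{-1}E_0$ is below a small constant. Then
\begin{gather}
\|Z\|_{X^1_\infty}+\|\bw\|_{X^2_2}+\e^{-1}\|\eta\|_{X^1_\infty}\ls\Lambda,\label{Z}\\
\|\mathcal Q[\bu]\|_{X^0_2}\ls\Lambda^2,\qquad\|\mathcal Q[\bu]-\mathcal Q[\tilde\bu]\|_{X^0_2}\ls\e^{-7}\Lambda\|\bu-\tilde\bu\|_\cX.\notag
\end{gather}
\end{proposition}

\begin{proof}
Lemma \ref{lem:tr} gives, in turn,
\[
\|\eta\|_{X^2_\infty}\ls\e^{-2}\|\bu\|_\cX,\qquad\|\bw\|_{X^2_2}\ls\e^{-5}\|\bu\|_\cX,\qquad\|\xi\|_{X^2_\infty}\ls\e^{-7}\|\bu\|_\cX .
\]
This proves \eqref{Z}. These three maps are linear, so the same bounds hold for differences. We apply Lemma \ref{lem:prod} to each term of \eqref{Q}, with $\na Z\in X^0_\infty$, $\na\bw\in X^1_2$ and $\na^2\bw\in X^0_2$. By \eqref{H3}, the remaining series has norm at most $\sum_{j\ge2}A^{j+1}(C\Lambda)^j\ls\Lambda^2$. It is differenced term by term.
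\end{proof}

\underline{Existence.} Consider the real fields in $\cX$ with $\|\bu\|_\cX\le2C_1\e^{-7}E_0$. On this ball $\Lambda\ls\e^{-14}E_0$. Map $\bu$ to the solution in \eqref{linear} with $\bff=\mathcal Q[\bu]$. By Proposition \ref{pro:Q}, this map has Lipschitz constant $O(\e^{-27}E_0)$, and its values have norm at most
\[
C_1\e^{-7}E_0\,(1+C\e^{-27}E_0).
\]
For small $c_0$ it is a contraction of the ball, and its fixed point solves \eqref{err}.

By \eqref{Z}, $|\na\xi|\le\frac12$. Since $\xi$ vanishes on the wall, $\Psi$ is a diffeomorphism of $\Omega$. Thus \eqref{ansatz} defines a solution of \eqref{CNS}, and it is strong by \eqref{Z} and the chain rule. The pointwise bounds
\[
|\varrho\circ\Psi-1|\ls|Z|,\qquad|(\bV-\bU)\circ\Psi|\ls|\bu|+\e^{-1}|\eta|,
\]
together with \eqref{Z}, give the estimate in the theorem.

\underline{Uniqueness.} We argue as in \cite{Ho}, with constants that may depend on $\e$ and on the solutions. Let $\Theta_1,\Theta_2$ be the flows of two strong solutions, and $\mathbf z_i=\pa_t\Theta_i$. Then
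\[
\varrho_0\pa_t\mathbf z_i=\dv\big(\mathbb A(\na\Theta_i)\na\mathbf z_i+\mathbb B(\varrho_0,\na\Theta_i)\big)+\varrho_0F(t,\Theta_{i,d}/\e)e_1 .
\]
On the relevant range of arguments, $\mathbb A$ is uniformly positive definite, and $\mathbb A,\mathbb B$ are Lipschitz. Let $\mathbf z=\mathbf z_1-\mathbf z_2$, so that $\|\Theta_1-\Theta_2\|_{H^1}\le\int_0^t\|\mathbf z\|_{H^1}$. The energy estimate shows that $n(t)=\|\mathbf z(t)\|_{L^2}^2+\int_0^t\|\mathbf z\|_{H^1}^2$ satisfies
\[
n(t)\le C\int_0^t\big(1+\|\na\mathbf z_2\|_{L^\infty}^2\big)\,n(s)\,ds .
\]
By Gronwall's lemma, $\mathbf z=0$. \qed

\section{The proof of Proposition \ref{pro:key}}\label{sec:key}

\subsection{The rescaled system}
Fix $k$ and put $\boldsymbol\al=\e k$, $\al=|\boldsymbol\al|$. For $\si>0$, we replace $(\rho_k,\bu_k,\bff_k)$ by $e^{-\si t}(\rho_k,\bu_k,\e\bff_k)(\e t,\e y)$. From now on $U$ stands for $U(\e t,y)$, extended to be constant in time outside $[0,1/\e]$. Each time derivative in \eqref{H2} then gains a factor $\e$. We write
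\[
\na=(i\boldsymbol\al,\pa_y),\qquad\Delta=\pa_y^2-\al^2,\qquad D=\pa_t+\si+i\al_1U .
\]
The system, posed for $t\in\R$ and $y>0$, is
\begin{equation}\label{sys}
\left\{\begin{aligned}
&D\rho+\dv\bu=0,\\
&D\bu+(U'u_d+\e U''\rho)e_1+\na\rho-\e\cL\bu=\bff .
\end{aligned}\right.
\end{equation}
We have $\re\ip{D\phi}\phi=\si\|\phi\|^2$ and $D^*=2\si-D$. For each $y$, the operator $D$ has a causal inverse on $L^2_t$ of norm at most $1/\si$. Since $[\pa_y,D]=i\al_1U'$, this inverse is bounded on $L^2_tH^j_y$ for $j\le2$.

We consider
\[
\bu\in\mathcal H:=H^1(\R;L^2)\cap L^2(\R;H^2\cap H^1_0),\qquad\rho=-D^{-1}\dv\bu\in H^1_tH^1_y,
\]
and we set
\[
\de=\sqrt{\e/\si},\qquad\Gamma=1+\al/\si,\qquad\ka=\de\,\Gamma .
\]

\begin{proposition}\label{pro:L2}
Let $d=2$ and $\al_1=\al\ge0$. There is $\ka_0=\ka_0(A,M,\mu)\in(0,1]$ such that if $\ka\le\ka_0$, then these solutions of \eqref{sys} satisfy $\|(\rho,\bu)\|\ls\e^{-2}\|\bff\|$.
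\end{proposition}

\begin{proof}[Proof of Proposition \ref{pro:key}, assuming Proposition \ref{pro:L2}]
Let $\lambda=4/\ka_0^2$ and $\si_k=\e\lambda\kk^{2/3}$. For every $\si\ge\si_k$ we have $\si\ge\e$ and $\ka\le2\lambda^{-1/2}=\ka_0$.

\underline{The $L^2$ bound.} After complex conjugation we may assume $k_1\ge0$. Let $\mathbf n=k/|k|$, or $\mathbf n=e_1$ if $k=0$. Then $(\rho,\bu\cdot\mathbf n,u_d)$ solves the two-dimensional system with profile $n_1U$, which again satisfies \eqref{H1} and \eqref{H2}. So Proposition \ref{pro:L2} applies to it. If $d=3$, the remaining component solves
\[
(D-\e\Delta)u_\perp=f_\perp-(e_1\cdot\mathbf n^\perp)(U'u_3+\e U''\rho),
\]
so that $\si\|u_\perp\|\ls\e^{-2}\|\bff\|$. In all cases,
\[
L:=\|(\rho,\bu)\|+\|\bff\|\ls\e^{-3}\|\bff\| .
\]

\underline{Derivatives.} Testing \eqref{sys} with $(\rho,\bu)$ gives
\[
\si\|(\rho,\bu)\|^2+\e\|\na\bu\|^2\ls L\|\bu\| .
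\]
Hence $(\si+\e(1+\al)^2)\|\bu\|\ls L$. Inserting this back, we get $(1+\al)(\|\rho\|+\|\na\bu\|)\ls L/\e$, and therefore $\|\pa_t\rho\|\le\|(\pa_t+\si)\rho\|\ls L/\e$.

Next we test the momentum equation with $\pa_t\bu$. The terms $\si\bu$ and $\e\cL\bu$ contribute no real part, and $\ip{\na\rho}{\pa_t\bu}=\ip{\pa_t\rho}{\dv\bu}$. This gives $\|\pa_t\bu\|\ls L/\e$.

As in \cite{MN}, we combine the normal momentum equation with $\pa_y$ of the continuity equation. Writing $\bu_h$ for the tangential components,
\[
\big(1+(1+\mu)\e D\big)\pa_y\rho=f_d-Du_d-\e\big(\al^2u_d+i\boldsymbol\al\cdot\pa_y\bu_h\big)-i(1+\mu)\e\al_1U'\rho .
\]
Testing with $\pa_y\rho$ gives $\|\pa_y\rho\|\ls L/\e$. The momentum equation now yields $\|\pa_y^2\bu\|\ls L/\e^2$. Altogether,
\begin{equation}\label{maxreg}
\|\pa_t\bu\|+\si\|\bu\|+\sum_{l\le2}(1+\al)^{2-l}\|\pa_y^l\bu\|\ls\e^{-5}\|\bff\|\qquad\text{for all }\si\ge\si_k .
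\end{equation}

\underline{Solvability.} Restrict the map $\bu\mapsto\bff$, from $\mathcal H$ to $L^2$, to functions that vanish for $t<0$. It depends continuously on $\si$ in operator norm. It differs from $\pa_t+\si-\e\cL$ by terms bounded by $C_{\e,k}(\|\bu\|+\si^{-1}\|\bu\|_{L^2_tH^2_y})$, so it is invertible for large $\si$. By \eqref{maxreg} and the method of continuity, it is invertible for $\si=\si_k$.

We extend $\bff$ by zero outside the given time interval, solve with $\si=\si_k$, and return to the original variables. Two derivatives cost $\e^{-2}$ and the source gains $\e$. Summing over $k$, we obtain
\[
\|\bu\|_{X^2_2}+\|\pa_t\bu\|_{X^0_2}\ls\e^{-6}\|\bff\|_{X^0_2}.
\]
The bound in $X^1_\infty$ follows by integrating in time the derivative of $\|\na\bu\|_{L^2_y}^2+\e^2\|\bu\|_{L^2_y}^2$ and using \eqref{maxreg}. Uniqueness on $[0,T]$ follows from the standard energy estimate.
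\end{proof}

\subsection{Acoustic and vortical parts}
It remains to prove Proposition \ref{pro:L2}. From here on $d=2$, $\bu=(u_1,u_2)$, and $\ka$ is small. If $\si\ge2A$, testing \eqref{sys} with $(\rho,\bu)$ gives $\frac\si2\|(\rho,\bu)\|\le\|\bff\|$, and we are done. So we assume $\si\le2A$. We shall use repeatedly that
\begin{equation}\label{rel}
\e=\si\de^2,\qquad\de\le\ka,\qquad\al\de\le\ka\si,\qquad(1+\al)\de\ls\ka,\qquad\e(1+\al)\ls\ka\de\si .
\end{equation}
Put
\[
N=\|(\rho,\bu)\|+\de\|\na\bu\|,\qquad N_f=\e^{-2}\|\bff\| .
\]

We write $D=S+ia$, where
\[
S=\pa_t+\si+i\al M/2,\qquad a=\al(U-M/2),\qquad|a|\le\al M/2 .
\]
Choose a smooth $\chi:\R_+\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac{3-M}4,\infty)$. Define the Fourier multipliers in time
\[
\Pi=\chi(|S|/\al),\qquad\Pi^c=1-\Pi,
\]
with $\Pi=0$ if $\al=0$. Note that $\Pi=0$ unless $\si\le\al$. With $\vartheta=\frac{3+M}4<1$, we have for each $y$
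\begin{align}
|D\phi|_2\le\vartheta\al|\phi|_2,\quad|(\si\pm\pa_t)\phi|_2\le\vartheta\al|\phi|_2&\qquad\text{if }\phi\in\operatorname{Ran}\Pi,\label{low}\\
\al|\phi|_2\le2|S\phi|_2,\quad|a\phi|_2\le M|S\phi|_2&\qquad\text{if }\phi\in\operatorname{Ran}\Pi^c.\label{high}
\end{align}

\begin{lemma}\label{lem:com}
For $l=1,2$,
\begin{gather*}
\|(1+y)[\Pi,a]\phi\|\ls\e\|\phi\|,\qquad\|D[\Pi,a]\phi\|\ls\e\al\|\phi\|,\\
\|(1+y)^2[\Pi,\pa_y^lU]\phi\|\ls\frac{\e}{\si+\al}\|\phi\|,\qquad\|(1+y)^2[\Pi,U']D\phi\|\ls\e\|\phi\| .
\end{gather*}
\end{lemma}

\begin{proof}
We may assume $\si\le\al$. After conjugation by $e^{i\al Mt/2}$, the operator $S$ becomes $\pa_t+\si$, and $\Pi$ becomes convolution with $\al K(\al t)$, where $K$ lies in a bounded subset of the Schwartz class. For a Lipschitz function $\psi(t)$, the commutator $[\Pi,\psi]$ has kernel $\al K(\al(t-s))(\psi(s)-\psi(t))$. We apply Young's inequality to this kernel and to its derivatives in $t$ and $s$. For the operator norms on $L^2_t$ this gives
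\[
\al\|[\Pi,\psi]\|+\|S[\Pi,\psi]\|+\|[\Pi,\psi]S\|\ls\|\pa_t\psi\|_{L^\infty}.
\]
Since $|a|\le\al$, the same holds with $D$ in place of $S$. Now use \eqref{H2} for each fixed $y$.
\end{proof}

As in \cite{WWZ}, we express the normal velocity through the continuity equation. This gives $u_2=DI_1+I_2$, where
\[
I_1=-\int_0^y\rho\,dz,\qquad I_2=-i\al\int_0^y\big(u_1(z)+(U(z)-U(y))\rho(z)\big)\,dz .
\]
By Hardy's inequality,
\begin{equation}\label{I}
\|I_1/y\|\ls N,\qquad\|I_2/y\|\ls\al N .
\end{equation}

The two parts of the solution are controlled by the next propositions, which are proved in Sections \ref{sec:ac} and \ref{sec:vor}.

\begin{proposition}\label{pro:ac}
For small $\ka$, $\ \|\Pi^c(\rho,\bu)\|+\de\|\na\Pi^c\bu\|\ls\ka N+N_f$.
\end{proposition}

\begin{proposition}\label{pro:vor}
For small $\ka$, $\ \|\Pi(\rho,\bu)\|+\de\|\na\Pi\bu\|\ls\ka^{1/4}(N+N_f)$.
\end{proposition}

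Adding them, we get $N\ls\ka^{1/4}N+N_f$. For small $\ka_0$ this proves Proposition \ref{pro:L2}.

\section{Acoustic estimates: Proof of Proposition \ref{pro:ac}}\label{sec:ac}

\subsection{The displacement}
Define $\xi=(\xi_1,\eta)\in H^1_t(H^2\cap H^1_0)$ by
\begin{equation}\label{xi}
D\xi=\bu+U'\eta\,e_1 .
\end{equation}
As in Section \ref{sec:err}, $\rho=-\dv\xi$. Hence \eqref{sys} reads
\begin{equation}\label{Galbrun}
D^2\xi-\na\dv\xi-\e\cL\bu=\bff+\big((\pa_tU')\eta-\e U''\rho\big)e_1 .
\end{equation}

We need rough bounds on $\xi$. Since $\eta=I_1+D^{-1}I_2$, the estimates \eqref{I} give $\|\eta/y\|\ls\Gamma N$. We then use \eqref{xi} and $\pa_y\eta=-\rho-i\al\xi_1$ to get
\begin{equation}\label{rough}
\|\eta/y\|+\|D\xi\|+\si\|\xi\|\ls\Gamma N,\qquad\al\|\xi\|+\|\na\eta\|\ls\Gamma^2N .
\end{equation}
Differentiating \eqref{xi} gives $\si\|\na\xi\|\ls\|\na\bu\|+\|\na\eta\|+\al\|\xi\|$. Since $\e=\si\de^2$, it follows that
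\begin{equation}\label{rough2}
\e\|\xi\|+\e\|\na\xi\|\ls\ka N .
\end{equation}

Let $\zeta=\Pi^c\xi$ and $\cZ=\|S\zeta\|+\|\dv\zeta\|$. By \eqref{high}, Hardy's inequality and $\pa_y\zeta_2=\dv\zeta-i\al\zeta_1$,
\begin{equation}\label{zeta}
\al\|\zeta\|+\|\na\zeta_2\|+\|\zeta_2/y\|\ls\cZ .
\end{equation}
We apply $\Pi^c$ and $\Pi^c\na$ to $\bu=S\xi+ia\xi-U'\eta e_1$, and obtain
\begin{equation}\label{uzeta}
\Pi^c\bu=(S+ia)\zeta+\mathcal R_0,\qquad\na\Pi^c\bu=(S+ia)\na\zeta+\mathcal R_1 .
\end{equation}
Up to constant factors, the entries of $\mathcal R_0$ and $\mathcal R_1$ are sums of
\[
[\Pi,a]\xi,\quad[\Pi,a]\na\xi,\quad\Pi^c(U'\eta),\quad\Pi^c(U''\eta),\quad\Pi^c(U'\na\eta),\quad\al\,\Pi^c(U'\xi).
\]
The first two are $O(\ka N)$ by Lemma \ref{lem:com} and \eqref{rough2}. In the other four we commute $\Pi^c$ with $U'$ or $U''$. The main terms are $O(\cZ)$ by \eqref{zeta}. By Lemma \ref{lem:com} and \eqref{rough}, the commutators are bounded by $C\frac\e{\si\Gamma}\Gamma^2N\ls\ka N$. Thus
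\begin{equation}\label{R}
\|\mathcal R_0\|+\|\mathcal R_1\|\ls\cZ+\ka N .
\end{equation}

\subsection{The energy estimate}
Applying $\Pi^c$ to \eqref{Galbrun}, we find
\begin{equation}\label{Gz}
D^2\zeta-\na\dv\zeta-\e\cL\Pi^c\bu=\mathbf H,
\end{equation}
where
\[
\mathbf H=\Pi^c\bff+\Pi^c\big((\pa_tU')\eta-\e U''\rho\big)e_1+i[\Pi,a]D\xi+iD[\Pi,a]\xi .
\]
Lemma \ref{lem:com} and \eqref{rough} give
\[
\|\mathbf H\|\ls\|\bff\|+\e\Gamma^2N\ls\si(N_f+\ka^2N).
\]
We test \eqref{Gz} with $S\zeta$, which vanishes on the wall.

\underline{The inertial term.} Using $S\zeta=D\zeta-ia\zeta$ and $D^*=2\si-D$, we compute
\[
\re\ip{D^2\zeta}{S\zeta}=\si\big(\|S\zeta\|^2-\|a\zeta\|^2\big)+\re\ip{D\zeta}{i(\pa_ta)\zeta}.
\]
By \eqref{high} and $|\pa_ta|\ls\e\al$, this is at least $\si(1-M^2-C\de^2)\|S\zeta\|^2$.

\underline{The pressure term.} Since $S$ has constant coefficients,
\[
-\re\ip{\na\dv\zeta}{S\zeta}=\si\|\dv\zeta\|^2 .
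\]

\underline{The viscous term.} We integrate by parts and insert the second identity in \eqref{uzeta}, together with its trace. Applying \eqref{high} to $\na\zeta$ and to $\dv\zeta$ gives
\[
-\e\re\ip{\cL\Pi^c\bu}{S\zeta}\ge\e(1-M)\|S\na\zeta\|^2-C\e\|\mathcal R_1\|\,\|S\na\zeta\| .
\]

We add these three bounds, divide by $\si$ and use \eqref{R}:
\[
\cZ^2+\de^2\|S\na\zeta\|^2\ls\de^2(\cZ+\ka N)^2+(N_f+\ka^2N)\cZ .
\]
For small $\ka$ this gives $\cZ+\de\|S\na\zeta\|\ls\ka N+N_f$. The proposition follows from $\Pi^c\rho=-\dv\zeta$, \eqref{high}, \eqref{uzeta} and \eqref{R}. \qed

\section{Potential vorticity estimates under an artificial boundary condition: Proof of Proposition \ref{pro:vor}}\label{sec:vor}

We may assume $\Pi\ne0$, so that $\e\le\si\le\al$.

\subsection{Equations of the vortical part}
Set
\[
(u,v)=\Pi\bu,\qquad p=\Pi\rho-(1+\mu)\e\dv(u,v),\qquad\om=\pa_yu-i\al v .
\]
These functions lie in the range of $\Pi$, so \eqref{low} applies to them. By \eqref{rel},
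\begin{equation}\label{prho}
\|p-\Pi\rho\|\ls\si\de N\ls\ka N .
\end{equation}
We have $\cL(u,v)=(1+\mu)\na\dv(u,v)+(\pa_y\om,-i\al\om)$. Applying $\Pi$ to \eqref{sys} therefore gives
\begin{align}
Dp+i\al u+\pa_yv&=g,\label{e1}\\
Du+U'v+i\al p&=\e\pa_y\om+G_1,\label{e2}\\
Dv+\pa_yp&=-i\e\al\om+G_2,\label{e3}
\end{align}
where $(G_1,G_2)=\Pi\bff+\mathbf G^0$ and
\begin{align*}
g&=-i[\Pi,a]\rho-(1+\mu)\e D\dv(u,v),\\
\mathbf G^0&=-i[\Pi,a]\bu-\big([\Pi,U']u_2+\e\Pi(U''\rho)\big)e_1 .
\end{align*}
We insert $u_2=DI_1+I_2$ in the commutator with $U'$. Lemma \ref{lem:com} and \eqref{I} then give
\begin{equation}\label{G}
\|(1+y)\mathbf G^0\|\ls\e N,\qquad\|(G_1,G_2)\|\ls\e(N+N_f).
\end{equation}
Similarly, $\|g\|\ls\e N+\e\al\|\dv(u,v)\|$, while $\|\dv(u,v)\|\le\al\|p\|+\|g\|$ by \eqref{e1}. Since $\e\al\ls\ka$ is small,
\begin{equation}\label{g}
\|g\|\ls\e N+\e\al^2\|p\|\ls\ka^2\si N .
\end{equation}

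The potential vorticity is $q=\om-U'p\in H^1_tH^1_y$. Take $\pa_y$ of \eqref{e2}, subtract $i\al$ times \eqref{e3}, and subtract $U'$ times \eqref{e1}. The result is
\begin{equation}\label{PV}
(D-\e\Delta)q=-U''v+\dv\mathbf B+B_0,
\end{equation}
where
\[
\mathbf B=\e\na(U'p)+(-G_2,G_1),\qquad B_0=-U'g-(\pa_tU')p .
\]

\subsection{The weight and the decomposition}
Let $\theta=\de/\sqrt\ka$. By \eqref{rel},
\begin{equation}\label{theta}
\de\le\theta\le1,\qquad\theta\al\le\sqrt\ka\,\si,\qquad\frac\e{\de\theta}=\sqrt\ka\,\si,\qquad\frac\e{\theta^2}=\ka\si .
\end{equation}
Define
\[
W=\frac{1+M}2-U,\qquad b=A\e^2-U'',\qquad b_0=\frac{\theta^2}{(y+\theta)^2}+\theta^2\al^2,\qquad m=\frac W{b+b_0},
\]
and $\|\phi\|_m=\|m^{1/2}\phi\|$. By \eqref{H1}, $b\ge0$ and $\frac{1-M}2\le W\le\frac{1+M}2$. Moreover, $b_0\ge\de^2\si^2\ge\e^2$.

\begin{lemma}\label{lem:m}
We have
\[
1\ls m\le\theta^{-2}\min\{(1+y)^2,\e^{-2}\},\qquad|\pa_tm|\ls\ka\si\,m,\qquad|m'|\ls m/\theta .
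\]
\end{lemma}

\begin{proof}
The first claim follows from $b+b_0\ls1$ and $b_0\ge\theta^2\max\{(1+y)^{-2},\e^2\}$. The second follows from $|\pa_tW|\ls\e$ and $|\pa_tb|\ls\e(1+y)^{-2}\le\e\theta^{-2}b_0$.

For the third, note that $|W'|\ls1$ and $|b_0'|\le2b_0/\theta$. So it suffices to show $\theta|b'|\ls b+b_0$. For $y\le\theta$ this holds because $b_0\ge\frac14$. For $y\ge\theta$, Taylor's formula and \eqref{H2} give
\[
0\le b(y\pm\theta)\le b(y)\pm\theta b'(y)+C\theta^2(1+y)^{-2},
\]
and hence $\theta|b'|\le b+Cb_0$.
\end{proof}

We decompose $q=q_{slip}+q_{bc}$, where $q_{bc}\in L^2_tH^1_y$ solves
\begin{equation}\label{qbc}
(D-\e\Delta)q_{bc}=0,\qquad q_{bc}|_{y=0}=q|_{y=0}.
\end{equation}
Then $q_{slip}$ solves \eqref{PV} with the artificial condition $q_{slip}|_{y=0}=0$. Let
\[
\cE=N+N_f+\|q_{slip}\|_m+\de\|\na q_{slip}\|_m .
\]
The following proposition is proved in Section \ref{sec:bc}.

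\begin{proposition}\label{pro:bc}
For small $\ka$, problem \eqref{qbc} has a solution for which
\begin{gather}
\|\na p\|\ls\cE,\label{nap}\\
|\ip{Wv}{q_{bc}}|+\e|\ip{\pa_y\om}{Wp}|\ls\ka\si\cE^2 .\label{bcerr}
\end{gather}
\end{proposition}

In particular, \eqref{g}, \eqref{nap} and \eqref{rel} give
\begin{equation}\label{g2}
\|g\|\ls\e(1+\al)\cE\ls\ka\de\si\cE .
\end{equation}

\subsection{The estimate of $q_{slip}$}
We test the equation for $q_{slip}$ with $mq_{slip}$. There are no boundary terms. Since $-U''m=W-(b_0+A\e^2)m$, we obtain
\[
\si\|q_{slip}\|_m^2+\e\|\na q_{slip}\|_m^2-\re\ip{Wv}{q_{slip}}=T^1+T^2+T^3+T^4,
\]
where
\begin{align*}
T^1&=\tfrac12\ip{(\pa_tm)q_{slip}}{q_{slip}}-\e\re\ip{\pa_yq_{slip}}{m'q_{slip}},&T^2&=-\re\ip{(b_0+A\e^2)v}{mq_{slip}},\\
T^3&=-\re\ip{\mathbf B}{\na(mq_{slip})},&T^4&=\re\ip{B_0}{mq_{slip}}.
\end{align*}

\underline{Estimate of $T^1$.} By Lemma \ref{lem:m} and \eqref{theta},
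\[
|T^1|\ls\Big(\ka\si+\frac\e{\de\theta}\Big)\cE^2\ls\sqrt\ka\,\si\cE^2 .
\]

\underline{Estimate of $T^2$.} By \eqref{e1}, \eqref{low} and \eqref{g}, we have $\|\pa_yv\|\ls\al N$. Since $\e^2\le b_0$ and $b_0m\le1$, Hardy's inequality gives
\[
|T^2|\ls\|b_0^{1/2}v\|\,\cE\ls\theta\big(\|\pa_yv\|+\al\|v\|\big)\cE\ls\theta\al\,\cE^2\le\sqrt\ka\,\si\cE^2 .
\]

\underline{Estimate of $T^3$.} By Lemma \ref{lem:m}, \eqref{H2}, \eqref{G} and \eqref{nap},
\[
\|\mathbf B\|_m\ls\theta^{-1}\big(\e\|(1+y)\na(U'p)\|+\|(1+y)\mathbf G^0\|+\e^{-1}\|\bff\|\big)\ls\frac\e\theta\,\cE .
\]
Hence $|T^3|\ls(\de^{-1}+\theta^{-1})\|\mathbf B\|_m\,\cE\ls\sqrt\ka\,\si\cE^2$.

\underline{Estimate of $T^4$.} In the same way, \eqref{g2} gives $\|B_0\|_m\ls\theta^{-1}(\|g\|+\e N)\ls\ka\si\cE$. So $|T^4|\ls\ka\si\cE^2$.

We have shown that
\begin{equation}\label{slip}
\si\|q_{slip}\|_m^2+\e\|\na q_{slip}\|_m^2-\re\ip{Wv}{q_{slip}}\le C\sqrt\ka\,\si\cE^2 .
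\end{equation}

\subsection{Closing the estimate}
We test \eqref{e1}, \eqref{e2}, \eqref{e3} with $p-Wu$, $u-Wp$, $v$ respectively, add, and take real parts.

The terms containing $D$ give
\[
\si\big(\|(p,u,v)\|^2-2\re\ip{Wp}u\big)+\re\ip{(\pa_tW)p}u .
\]
The pair $\ip{\dv(u,v)}p+\ip{\na p}{(u,v)}$ is purely imaginary. So are $\ip{i\al u}{Wu}$, $\ip{i\al p}{Wp}$ and $\ip v{i\al Wv}$. Since $W'=-U'$, the remaining terms on the left give
\[
\re\big(-\ip{\pa_yv}{Wu}+\ip{U'v}{u-Wp}\big)=\re\ip v{W(\pa_yu-U'p)}=\re\ip{Wv}q .
\]
On the right, the no-slip condition gives $\ip{\pa_y\om}u-\ip{i\al\om}v=-\|\om\|^2$. Therefore
\begin{align*}
&\si\big(\|(p,u,v)\|^2-2\re\ip{Wp}u\big)+\e\|\om\|^2+\re\ip{Wv}{q_{slip}}\\
&\quad=-\re\big(\ip{Wv}{q_{bc}}+\e\ip{\pa_y\om}{Wp}+\ip{(\pa_tW)p}u\big)\\
&\qquad+\re\big(\ip g{p-Wu}+\ip{G_1}{u-Wp}+\ip{G_2}v\big).
\end{align*}
The right side is $O(\ka\si\cE^2)$ by \eqref{bcerr}, \eqref{G}, \eqref{g} and $|\pa_tW|\ls\e$. Since $0<W\le\frac{1+M}2$, the first bracket on the left is at least $\frac{1-M}2\|(p,u,v)\|^2$.

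We add \eqref{slip}. The terms $\re\ip{Wv}{q_{slip}}$ cancel, and after dividing by $\si$ we are left with
\[
\|(p,u,v)\|^2+\de^2\|\om\|^2+\|q_{slip}\|_m^2+\de^2\|\na q_{slip}\|_m^2\ls\sqrt\ka\,\cE^2 .
\]
Now $\|\na(u,v)\|^2=\|\om\|^2+\|\dv(u,v)\|^2$, and $\|\dv(u,v)\|\le\al\|p\|+\|g\|\ls\cE$. Together with \eqref{prho}, this gives
\[
\|\Pi(\rho,\bu)\|+\de\|\na\Pi\bu\|+\|q_{slip}\|_m+\de\|\na q_{slip}\|_m\ls\ka^{1/4}\cE .
\]
For small $\ka$, the terms of $\cE$ that contain $q_{slip}$ are absorbed on the left. This proves Proposition \ref{pro:vor}. \qed

\section{Construction of the boundary corrector: Proof of Proposition \ref{pro:bc}}\label{sec:bc}

We construct the corrector as $q_{bc}=q_{bc,S}+q_{bc,T}$. Nothing in this section uses \eqref{g2} or the estimates that follow it.

\subsection{The estimates of $q_{bc,S}$: the Stokes layer}
Let $\beta$ be the variable dual to $t$, and let $\gamma$ be the Fourier multiplier with symbol
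\[
\gamma=\sqrt{\al^2+(\si+i\beta)/\e},\qquad\re\gamma\ge1/\de,\qquad|\gamma|\le\sqrt2\re\gamma .
\]
Define
\[
h=\gamma^{-1}(q|_{y=0}),\qquad q_{bc,S}=\gamma e^{-\gamma y}h .
\]
Since $q|_{y=0}\in H^1_t$, we have $q_{bc,S}\in H^1_tL^2_y\cap L^2_tH^1_y$. This function solves $(\pa_t+\si-\e\Delta)q_{bc,S}=0$ and has the same trace as $q$. Also $\int_y^\infty q_{bc,S}=e^{-\gamma y}h$. By Plancherel's theorem,
\begin{equation}\label{S}
|e^{-\gamma y}h|_2\le e^{-y/\de}|h|_2,\qquad y\,|q_{bc,S}(y)|_2\ls e^{-y/(2\de)}|h|_2 .
\end{equation}

\subsection{The estimates of $q_{bc,T}$: the transport correction}
Let $q_{bc,T}\in L^2_tH^1_0$ be the solution of the coercive parabolic problem
\[
(D-\e\Delta)q_{bc,T}=-i\al Uq_{bc,S},\qquad q_{bc,T}|_{y=0}=0 .
\]
Then $q_{bc}$ solves \eqref{qbc}. Since $|U|\le Ay$, \eqref{S} gives
\[
\|e^{y/(4\de)}\al Uq_{bc,S}\|\ls\al\de^{1/2}|h|_2 .
\]
We test the equation with $e^{2\psi}q_{bc,T}$, where $\psi=\min\{y,\ell\}/(4\de)$. The term containing $\psi'$ is at most
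\[
\frac\e{2\de}\|e^\psi\pa_yq_{bc,T}\|\,\|e^\psi q_{bc,T}\|\le\frac\e4\|e^\psi\pa_yq_{bc,T}\|^2+\frac\si4\|e^\psi q_{bc,T}\|^2,
\]
so it is absorbed. Letting $\ell\to\infty$, we obtain
\begin{equation}\label{T}
\|e^{y/(4\de)}q_{bc,T}\|+\de\|\pa_yq_{bc,T}\|\ls\frac\al\si\de^{1/2}|h|_2\le\ka\de^{-1/2}|h|_2 .
\end{equation}

\begin{lemma}\label{lem:bc}
Let $u_{bc}=\int_y^\infty q_{bc}$. For small $\ka$,
\begin{gather}
|u_{bc}(y)|_2\ls e^{-y/(4\de)}|h|_2,\qquad|h|_2\le2|u_{bc}(0)|_2,\label{b1}\\
\int_0^\infty y^j|q_{bc}(y)|_2\,dy\ls\de^j|h|_2\qquad\text{for }j\in\{\tfrac12,1\}.\label{b2}
\end{gather}
Moreover, for $\phi\in\{p,Wp\}$,
\begin{equation}\label{b3}
\e|\ip{\pa_yq_{bc}}\phi|\ls\al|h|_2\Big(\int_0^\infty e^{-y/\de}|p(y)|_2\,dy+\de^{3/2}\|p\|\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{T} and the Cauchy--Schwarz inequality,
\[
|u_{bc}(y)-e^{-\gamma y}h|_2\ls\ka e^{-y/(4\de)}|h|_2 .
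\]
This gives \eqref{b1}. The bound \eqref{b2} follows in the same way from \eqref{S} and \eqref{T}.

For \eqref{b3}, write $\e\pa_yq_{bc,S}=-(\pa_t+\si+\e\al^2)e^{-\gamma y}h$ and move the operator onto $\phi$. By \eqref{low}, $\e\al\ls1$ and $|\pa_tW|\ls\e\le\al$, we have
\[
|(-\pa_t+\si+\e\al^2)\phi(y)|_2\ls\al|p(y)|_2 .
\]
With \eqref{S}, this yields the first term in \eqref{b3}. The second comes from $\e\|\pa_yq_{bc,T}\|\ls\al\de^{3/2}|h|_2$, which follows from \eqref{T}.
\end{proof}

\subsection{The estimate of the slip velocity}
The next lemma uses the inequality $\vartheta<1$, which says that the vortical part is subsonic.

\begin{lemma}\label{lem:ell}
For small $\ka$,
\begin{gather}
|h|_2+\|\na p\|+\sup_{y\ge0}\big(|p(y)|_2+|u(y)|_2\big)\ls\cE,\label{ell}\\
\e\|\pa_y(\om-q_{bc})\|\ls\ka\si\cE .\label{omreg}
\end{gather}
\end{lemma}

\begin{proof}
Put $\cE'=\cE+(1+\al)\de^{1/2}|h|_2$ and $X=\al\|(p,u,v)\|$. Since $m\gtrsim1$, we have $\|q_{slip}\|+\de\|\na q_{slip}\|\ls\cE$.

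\underline{Estimate of $p$.} By \eqref{rel}, $\e\al\|\om\|\ls N$. So \eqref{e3}, \eqref{low} and \eqref{G} give
\begin{equation}\label{pay}
\|\pa_yp\|\le\al\|v\|+C\cE .
\end{equation}
Since $\om-q_{bc}=q_{slip}+U'p$, it follows that
\[
\e\|\pa_y(\om-q_{bc})\|\ls\big(\si\de+\e(1+\al)\big)\cE\ls\ka\si\cE,
\]
which is \eqref{omreg}. By \eqref{omreg} and \eqref{b3}, $\e|\ip{\pa_y\om}p|\ls\cE'\|p\|$. Testing \eqref{e2} with $p$ and using \eqref{low}, we get
\begin{equation}\label{alp}
\al\|p\|\le\vartheta\al\|u\|+C\cE' .
\end{equation}

\underline{Estimate of $(u,v)$.} The function $\tilde u=u+u_{bc}$ satisfies
\begin{equation}\label{ut}
\pa_y\tilde u=i\al v+q_{slip}+U'p .
\end{equation}
We test \eqref{ut} with $i\al v$. Since $v|_{y=0}=0$, we have $\ip{\pa_y\tilde u}{i\al v}=\ip{i\al\tilde u}{\pa_yv}$. Using \eqref{e1} for $\pa_yv$, we find
\[
\al^2\|(u,v)\|^2=\ip{i\al u}{g-Dp}+\ip{i\al u_{bc}}{\pa_yv}-\ip{q_{slip}+U'p}{i\al v}.
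\]
Here $(1+\al)\|u_{bc}\|\ls\cE'$ by \eqref{b1}. Also $\|g\|\ls\cE$ by \eqref{g}, so that $\|\pa_yv\|\ls X+\cE$. With \eqref{low} and \eqref{alp}, we obtain
\[
\al^2\|(u,v)\|^2\le\vartheta^2\al^2\|u\|^2+C\cE'(X+\cE).
\]
Since $\vartheta<1$, this inequality and \eqref{alp} give $X\ls\cE'$.

\underline{Estimate of $h$.} The bound on $X$ and \eqref{ut} give $(1+\al)\|\tilde u\|+\|\pa_y\tilde u\|\ls\cE'$. By the no-slip condition, $\tilde u(0)=u_{bc}(0)$. Hence \eqref{b1}, the inequality $\sup_y|\tilde u|_2^2\le2\|\tilde u\|\|\pa_y\tilde u\|$ and \eqref{rel} yield
\[
(1+\al)|h|_2^2\ls(1+\al)\sup_y|\tilde u|_2^2\ls\cE'^2\ls\cE^2+\ka(1+\al)|h|_2^2 .
\]
For small $\ka$ the last term is absorbed. Thus $(1+\al)|h|_2^2\ls\cE^2$, and so $\cE'\ls\cE$.

Finally, the bound on $\na p$ follows from $X\ls\cE$ and \eqref{pay}. The bounds on the suprema follow from $u=\tilde u-u_{bc}$ and $\sup_y|p|_2^2\le2\|p\|\|\pa_yp\|$.
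\end{proof}

\subsection{Proof of Proposition \ref{pro:bc}}
The bound \eqref{nap} is part of \eqref{ell}. Next, we integrate \eqref{e1} from the wall and use \eqref{low} and \eqref{ell}:
\[
|v(y)|_2\ls y^{1/2}\|g\|+y\,\al\,\cE .
\]
By \eqref{b2}, \eqref{g} and \eqref{ell},
\[
|\ip{Wv}{q_{bc}}|\ls\big(\de^{1/2}\|g\|+\al\de\,\cE\big)|h|_2\ls(\ka^2\si+\al\de)\cE^2 .
\]
By \eqref{omreg}, \eqref{b3} and \eqref{ell},
\[
\e|\ip{\pa_y\om}{Wp}|\ls(\ka\si+\al\de)\cE^2 .
\]
Since $\al\de\le\ka\si$, these two bounds give \eqref{bcerr}. This completes the proof of Proposition \ref{pro:bc}, and with it the proofs of Theorems \ref{thm:lin} and \ref{thm:main}. \qed

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989).
\bibitem{CWZ} Q. Chen, D. Wu and Z. Zhang, \emph{On the $L^\infty$ stability of Prandtl expansions in Gevrey class}, arXiv:2004.09755.
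\bibitem{Da} R. Danchin, \emph{A Lagrangian approach for the compressible Navier--Stokes equations}, Ann. Inst. Fourier 64 (2014).
\bibitem{FS} J. L. Friedman and B. F. Schutz, \emph{Lagrangian perturbation theory of nonrelativistic fluids}, Astrophys. J. 221 (1978).
\bibitem{Ga} H. Galbrun, \emph{Propagation d'une onde sonore dans l'atmosph\`ere et th\'eorie des zones de silence}, Gauthier-Villars, 1931.
\bibitem{GIM} D. G\'erard-Varet, S. Iyer and Y. Maekawa, \emph{Improved well-posedness for the Triple-Deck and related models via concavity}, arXiv:2205.15829.
\bibitem{GMM} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, \emph{Gevrey stability of Prandtl expansions for 2-dimensional Navier--Stokes flows}, Duke Math. J. 167 (2018).
\bibitem{GMM1} D. G\'erard-Varet, Y. Maekawa and N. Masmoudi, \emph{Optimal Prandtl expansion around concave boundary layer}, arXiv:2005.05022.
\bibitem{Gr} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
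\bibitem{GGN} E. Grenier, Y. Guo and T. Nguyen, \emph{Spectral instability of characteristic boundary layer flows}, Duke Math. J. 165 (2016).
\bibitem{GW} Y. Guo and Y. Wang, \emph{Validity of Prandtl expansion for steady compressible Navier--Stokes--Fourier flows}, arXiv:2501.13360.
\bibitem{Ho} D. Hoff, \emph{Uniqueness of weak solutions of the Navier--Stokes equations of multidimensional, compressible flow}, SIAM J. Math. Anal. 37 (2006).
\bibitem{HMRW} D. Holm, J. Marsden, T. Ratiu and A. Weinstein, \emph{Nonlinear stability conditions and a priori estimates for barotropic hydrodynamics}, Phys. Lett. A 98 (1983).
\bibitem{LYZ} S. Li, T. Yang and Z. Zhang, \emph{Structural stability of boundary layers in the entire subsonic regime}, preprint.
\bibitem{Mae} Y. Maekawa, \emph{On the inviscid limit problem of the vorticity equations for viscous incompressible flows in the half-plane}, Comm. Pure Appl. Math. 67 (2014).
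\bibitem{MWWZ} N. Masmoudi, Y. Wang, D. Wu and Z. Zhang, \emph{Tollmien--Schlichting waves in the subsonic regime}, arXiv:2305.03229.
\bibitem{MWWZ1} N. Masmoudi, Y. Wang, D. Wu and Z. Zhang, \emph{Mack modes in supersonic boundary layer}, arXiv:2405.04853.
\bibitem{MN} A. Matsumura and T. Nishida, \emph{Initial boundary value problems for the equations of motion of compressible viscous and heat-conductive fluids}, Comm. Math. Phys. 89 (1983).
\bibitem{Pa} M. Paddick, \emph{The strong inviscid limit of the isentropic compressible Navier--Stokes equations with Navier boundary conditions}, arXiv:1410.2811.
\bibitem{Ri} P. Ripa, \emph{General stability conditions for zonal flows in a one-layer model on the $\beta$-plane or the sphere}, J. Fluid Mech. 126 (1983).
\bibitem{SC} M. Sammartino and R. Caflisch, \emph{Zero viscosity limit for analytic solutions of the Navier--Stokes equation on a half-space, I and II}, Comm. Math. Phys. 192 (1998).
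\bibitem{Sq} H. B. Squire, \emph{On the stability for three-dimensional disturbances of viscous fluid flow between parallel walls}, Proc. Roy. Soc. London A 142 (1933).
\bibitem{Su} F. Sueur, \emph{On the inviscid limit for the compressible Navier--Stokes system in an impermeable bounded domain}, J. Math. Fluid Mech. 16 (2014).
\bibitem{WW} C. Wang and Y. Wang, \emph{Optimal Gevrey stability of hydrostatic approximation for the Navier--Stokes equations in a thin domain}, arXiv:2206.03873.
\bibitem{WWZ} C. Wang, Y. Wang and Z. Zhang, \emph{Zero-viscosity limit of the compressible Navier--Stokes equations in the analytic setting}, arXiv:2305.09393.
\bibitem{YZ} T. Yang and Z. Zhang, \emph{Linear instability analysis on compressible Navier--Stokes equations with strong boundary layer}, arXiv:2203.17195.
\end{thebibliography}

\end{document}
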